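\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{The}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Rem}[Lem]{Remark}
\newtheorem{Defi}{Definition}

\def\C{\mathbf C}
\def\B{\mathbf B}
\def\A{\mathcal A}
\def\res{\operatorname{res}}
\def\trdeg{\operatorname{trdeg}}
\def\Sing{\operatorname{Sing}}
\def\fin{\hfill$\diamond$\medskip}

\title{Lipschitz stratifications \\ by discriminants of generic projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\bf Abstract.}
We show that a Lipschitz stratification, in the sense of Mostowski, of a complex algebraic germ $(X,0)$ of pure dimension $d$ is obtained by iterating a single operation: the skeleton $X^{j-1}$ is the union of the preimages in $X^j$ of the discriminant loci of $\max(1,j-1)$ generic linear projections of $X^j$. If $X$ is a hypersurface, one may take for $X^{d-1}$ the singular locus together with $d-1$ generic polar varieties. This answers, for algebraic sets, a question of Parusi\'nski on the construction of Lipschitz stratifications by Zariski's method. We prove that the number $d-1$ is optimal. In particular, the conjecture of Henry and Mostowski, which is a theorem for families of surfaces in $\C^3$, does not extend to families of hypersurfaces of higher dimension.
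\end{quote}

\section*{Introduction}

A stratification of a complex analytic set is {\it Lipschitz} if the Lipschitz vector fields tangent to its strata extend from each skeleton to the next one, with control of the constant. Mostowski introduced these stratifications and proved their existence in \cite{M1}. By integrating the vector fields he obtained local bi-Lipschitz triviality along the strata. The existence theorem was later extended to semi-analytic and definable sets (see \cite{P1}, \cite{NV} and \cite{HY}). These constructions have many stages, and introduce auxiliary subsets which are hard to describe in terms of the singularity.

Zariski's theory of equisingularity rests on a much simpler operation: one projects a hypersurface generically, takes the discriminant, and starts again (see \cite{Z}). Equisingularity in this sense implies Whitney's conditions (see \cite{S}). Its relation with Lipschitz stratifications is understood in low dimension. For a surface in $\C^3$, the singular locus and one generic polar curve form the one-dimensional skeleton of a Lipschitz stratification (see \cite{M2} and \cite{PP}). Henry and Mostowski conjectured the same for generically Zariski equisingular families of such surfaces, and Parusi\'nski and P\u aunescu proved it in \cite{PP}. In his survey \cite{P2}, Parusi\'nski asks whether Zariski equisingularity provides a ``natural'' way of constructing Lipschitz stratifications in general.

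In this paper we answer this question for complex algebraic sets of any dimension and codimension. Zariski's operation does produce Lipschitz stratifications, on condition that several generic projections are used at each step, and we determine how many.

The construction is the following. Given the skeleton $X^j$, choose $\max(1,j-1)$ generic systems of linear coordinates, and let $X^{j-1}$ be the union of the preimages of their discriminant loci. Nothing else is added, and each step depends only on the preceding skeleton. The result is a Lipschitz stratification of the germ $(X,0)$. With $j$ systems of coordinates at the step $j$ we get a Lipschitz stratification of the whole affine variety (see Theorem \ref{strat}). Both statements follow from one extension theorem: if a Lipschitz vector field is tangent to these preimages, then its component tangent to $X$ is again Lipschitz (see Theorem \ref{normal}). For a hypersurface, tangency to the critical loci is enough.

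In the opposite direction, we give for each $d\geq 3$ an isolated hypersurface singularity of dimension $d$ for which $d-2$ generic projections, linear or not, are insufficient, whatever the lower skeleta may be (see Theorem \ref{sharp}). The same holds for the trivial family with this fibre. Thus Zariski's single projection suffices for surfaces and for no higher dimension.

We prove the extension theorem over a valued field of sequences. Valued fields were applied to Lipschitz stratifications by Halupczok and Yin in \cite{HY}. As in Mostowski's work, the main point is to bound the logarithmic derivatives of the differences of the branches of $X$. We restrict the branches to a generic line in the target of a projection. Using an identity of Brian\c con and Henry and of Teissier (see \cite{BH}, \cite{T} and \cite{PP}), we show that the points of the discriminant on this line move in a Lipschitz way. Two ultrametric maximum principles then give the required bounds, with no auxiliary stratification of the target. The number of projections comes from Abhyankar's inequality.

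The positive results are proved only for algebraic sets. Isolated analytic hypersurface singularities are covered after a change of coordinates, by finite determinacy. We do not decide whether the parameter space of every generically Zariski equisingular family is a stratum of some Lipschitz stratification.

\section{Lipschitz stratifications and generic projections}

We recall the definition of Lipschitz stratifications, describe the construction, and reduce it to a statement about one vector field.

\subsection{A reminder on Lipschitz stratifications}\label{reminder}

Consider a filtration of $X\subset\C^N$ by closed analytic subsets
\[
X=X^d\supset X^{d-1}\supset\cdots\supset X^l\neq\emptyset,\qquad X^{l-1}=\emptyset,
\]
such that each $X^j\setminus X^{j-1}$ is empty or smooth of dimension $j$. A vector field on a subset of $X$ is {\it stratified} if it is tangent to $X^j$ at the points of $X^j\setminus X^{j-1}$, for all $j$. By Proposition 1.5 of \cite{P1} (see also \cite{PP}, \S 2.2), Mostowski's conditions are equivalent to the following one.

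\begin{Defi}
The filtration is a Lipschitz stratification if there is a constant $C$ with this property: whenever $X^{j-1}\subset W\subset X^j$, every stratified $L$-Lipschitz vector field on $W$, bounded by $B$ on $W\cap X^l$, extends to a stratified $C(L+B)$-Lipschitz vector field on $X^j$.
\end{Defi}

For germs, the vector field is given in a small neighbourhood of the origin and the extension is required in a smaller one, independent of the field.

\subsection{The filtration defined by the discriminants}

Let $X\subset\C^N$ be a reduced algebraic set of pure dimension $d$, with $1\leq d<N$, defined over a finitely generated subfield $k$ of $\C$. Put $c=N-d$ and $m=\deg X$. A {\it frame} is a system of linear coordinates
\[
a=(x_1,\dots,x_d,z_1,\dots,z_c)
\]
on $\C^N$. We write $\pi=(x_1,\dots,x_d)$ and $z=(z_1,\dots,z_c)$. A finite set of frames is {\it generic} if all their coefficients together are algebraically independent over $k$.

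For a generic frame the map $\pi|X$ is finite of degree $m$. The image of $X$ by $(\pi,z_\alpha)$ is a hypersurface, whose reduced equation $F_\alpha(x,Y)$ has total degree $m$ and is monic of degree $m$ in $Y$.

\begin{Defi}
The discriminant locus $\Delta_a\subset\C^d$ is the zero set of the product of the discriminants of $F_1,\dots,F_c$ with respect to $Y$. We put
\[
Z_a(X)=X\cap\pi^{-1}(\Delta_a).
\]
If $c=1$ we denote by $\Sigma_a(X)\subset Z_a(X)$ the critical locus $F_1=\partial_YF_1=0$, which is the union of $\Sing X$ and the polar variety of $\pi$.
\end{Defi}

The sets $Z_a(X)$ and $\Sigma_a(X)$ contain $\Sing X$, and are empty or of pure dimension $d-1$. Over a ball disjoint from $\Delta_a$, the set $X$ is the union of the graphs of $m$ holomorphic {\it branches} $\xi_i=(\xi_{i1},\dots,\xi_{ic})$, and the differences $\xi_{i\alpha}-\xi_{j\alpha}$, for $i\neq j$, have no zeros.

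Let $\Pi_p$ be the orthogonal projection onto the tangent space of $X$ at a smooth point $p$. For a vector field $V$ on $\C^N$ we put $V^\perp(p)=V(p)-\Pi_pV(p)$ at the smooth points of $X$, and $V^\perp=0$ on $\Sing X$.

\begin{The}\label{normal}
Let $\A$ be a generic set of frames. For $a\in\A$ let $S_a=Z_a(X)$; if $c=1$ one may take instead $S_a=\Sigma_a(X)$. Let $V$ be an $L$-Lipschitz vector field on $\C^N$ which is tangent to each $S_a$ at its smooth points.
\begin{enumerate}
\item If $\#\A\geq d$, then $V^\perp$ is $CL$-Lipschitz on $X$.
\item If $0\in\Sing X$ and $\#\A\geq\max(1,d-1)$, then $V^\perp$ is $CL$-Lipschitz on a neighbourhood of $0$ in $X$.
\end{enumerate}
The constant $C$ and the neighbourhood do not depend on $V$.
\end{The}

This theorem is proved in section \ref{proof}. Choose now disjoint sets of frames $\A_d,\dots,\A_1$ whose union is generic, and define
\begin{equation}\label{filtration}
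X^d=X,\qquad X^{j-1}=\bigcup_{a\in\A_j}Z_a(X^j).
\end{equation}
Each $\A_j$ is generic over a field of definition of $X^j$.

\begin{The}\label{strat}
If $\#\A_j=j$ for all $j$, the filtration {\rm(\ref{filtration})} is a Lipschitz stratification of $X$. If $0\in X$ and $\#\A_j=\max(1,j-1)$ for all $j$, it is a Lipschitz stratification of the germ $(X,0)$. If $X$ is a hypersurface, both assertions remain true when $Z_a(X)$ is replaced by $\Sigma_a(X)$ in the first step.
\end{The}
{\em Proof.}
Let $v$ be a stratified $L$-Lipschitz field on $W$, where $X^{j-1}\subset W\subset X^j$ and $j\geq1$. Extend its real coordinates to obtain a $\sqrt{2N}L$-Lipschitz field $V$ on $\C^N$. Since $X^{j-1}\setminus X^{j-2}$ is dense in $X^{j-1}$, the field $V$ satisfies, by continuity, the hypothesis of Theorem \ref{normal} for $X^j$. For the same reason $V^\perp$ vanishes on $X^{j-1}$. It also vanishes on $W\setminus X^{j-1}$. Hence $V-V^\perp$ is the required extension.

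Consider the local assertion. If $0\in\Sing X^j$, then $0\in X^{j-1}$ and $\|V(0)\|\leq B$. We multiply $V$ by a fixed cut-off function and apply the second part of Theorem \ref{normal}. If $X^j$ is smooth at $0$, then $0\notin X^{j-1}$ by Bertini's theorem, so $X^j$ is the last germ of the filtration. In this case the extension property holds because $\Pi_p$ depends smoothly on $p$.
\fin

\begin{Rem}
If $(X,0)$ is the total space of a family with parameter space $T\subset X$, and if the filtration {\rm(\ref{filtration})} of the germ ends at $T$, then $T$ is a stratum of a Lipschitz stratification. The family is then bi-Lipschitz trivial, by \cite{M1}.
\end{Rem}

\section{Algebraic functions over a field of sequences}

We introduce the valued field in which the estimates are made, and prove the lemmas on generic parameters that we need.

\subsection{The valued field}

Fix a non-principal ultrafilter on the positive integers, and let $K$ be the corresponding ultrapower of $\C$. It is an algebraically closed field containing $\C$, whose elements are classes of sequences. The bounded sequences form a valuation ring with residue field $\C$; the residue $\bar t$ of $t$ is its limit along the ultrafilter. We denote by $|\cdot|$ the associated ultrametric absolute value, whose value group is divisible. We keep $\|\cdot\|$ for the Euclidean norm. Thus $|u|\leq|v|$ means that $\|u_n\|\leq C\|v_n\|$ for some $C$ and almost all $n$. For vectors and matrices $|\cdot|$ is the maximum over the entries. It is unchanged by complex linear changes of coordinates.

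For a polynomial $P=\sum P_\mu T^\mu$ over $K$ and a radius $r\in|K^*|$, put
\[
|P|_r=\max|P_\mu|\,r^{\deg\mu}.
\]
The {\it reduction} of $P\neq0$ at the radius $r$ is the residue of $P(\hat rT)/\gamma$, where $|\hat r|=r$ and $|\gamma|=|P|_r$. If $|T|\leq r$ then $|P(T)|\leq|P|_r$, with equality exactly when the reduction does not vanish at the residue of $T/\hat r$. Norms and reductions extend multiplicatively to rational functions. For a polynomial, or a rational function of one variable, we have:
\begin{quote}
$(*)$ The function $r\mapsto|P|_r$ is piecewise monomial, with finitely many pieces. Its exponent just below $r$ is the order at $0$ of the reduction at $r$, and its exponent just above $r$ is the degree of this reduction.
\end{quote}
We write $|P|_{\eta,r}$ when the centre is $\eta$ instead of $0$.

The subfields $K_1\subset K$ that we use have finite transcendence degree over $\mathbf Q$, and their residue fields $\res K_1\subset\C$ are countable. Abhyankar's inequality (see \cite{B}, Chapter VI, \S 10.3) gives, for $K_1\subset K_2$,
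\begin{equation}\label{abh}
\trdeg(\res K_2/\res K_1)\leq\trdeg(K_2/K_1).
\end{equation}
The inequality is strict if $K_1\subset\C$ and $K_2$ contains an element with $0<|u|<1$.

A tuple $t$ of complex numbers is {\it generic over} $K_1$ if its entries are algebraically independent over $\res K_1$. Equivalently, $|P(t)|=|P|_1$ for every polynomial $P$ over $K_1$. In this case $\res K_1(t)=(\res K_1)(t)$, and $t$ is also generic over the algebraic closure of $K_1$.

\begin{Lem}\label{choice}
Let $\A$ be a set of frames whose coefficients are algebraically independent over a subfield $k'\subset\C$. If $K_1\supset k'$ and $\trdeg(\res K_1/k')<\#\A$, then one of the frames is generic over $K_1$.
\end{Lem}
{\em Proof.}
Otherwise the coefficients have transcendence degree at most $(N^2-1)\#\A$ over $\res K_1$, and therefore less than $N^2\#\A$ over $k'$.
\fin

\subsection{Three lemmas}

Let $\B$ be the open unit ball of $\C^h$, and $\tilde\B$ the set of $t\in K^h$ with $|t|\leq1$ and $\bar t\in\B$. A sequence of functions on $\B$ defines a function $\tilde\B\to K$.

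\begin{Lem}\label{alg}
Let $\varphi=(\varphi_n)$ be a sequence of non-zero holomorphic functions on $\B$, which are algebraic of bounded degree. There are $M\in|K^*|$ and a proper algebraic subset $H\subset\C^h$ such that $|\varphi(t)|=M$ whenever $\bar t\notin H$. For all $t,t'\in\tilde\B$ we have
\[
|\varphi(t)|\leq M,\qquad|\varphi(t)-\varphi(t')|\leq M|t-t'|,
\]
and the same bounds hold for the first derivatives of $\varphi$. If the $\varphi_n$ have no zeros, then $|\varphi|=M$ on all of $\tilde\B$.
\end{Lem}
{\em Proof.}
We have an equation $\sum R_i(t)\varphi^i=0$ with $R_i\in K[t]$ and $R_0\neq0$. Let $H$ be the union of the zero sets of the reductions of the non-zero $R_i$. If $\bar t\notin H$, then $|\varphi(t)|$ is one of the finitely many values $(|R_i|_1/|R_j|_1)^{1/(j-i)}$. Only one of them occurs. Indeed, any two points of $\B\setminus H$ are interior to a compact connected subset of $\B\setminus H$, on which the range of $\|\varphi_n\|$ is an interval; so two distinct values would give all the intermediate ones.

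Every point of $\B$ is the centre of a small circle, in a complex line, which avoids $H$. The maximum principle gives $|\varphi|\leq M$ on $\tilde\B$, and Cauchy's inequalities give the other bounds. For the last assertion apply the result to $1/\varphi$.
\fin

\begin{Lem}\label{der}
If $t$ is generic over $K_1$ and $\varphi\in K$ is algebraic over $K_1(t)$, then $|\partial\varphi/\partial t_i|\leq|\varphi|$.
\end{Lem}
{\em Proof.}
We may suppose $\varphi\neq0$. Let $R(T,Y)$ be an irreducible polynomial over $K_1$ with $R(t,\varphi)=0$. Let $D(T)$ be the product of its discriminant and its two extreme coefficients with respect to $Y$. The reduction of $D$ does not vanish at $t$. Hence there is a ball centred at $t$ on which almost all $D_n$ have no zeros. On this ball the roots $\varphi_n$ extend to holomorphic functions without zeros, and lemma \ref{alg} applies.
\fin

The next lemma is a form of Mostowski's regular projections \cite{M1}.

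\begin{Lem}\label{reg}
Let $\Gamma\subset K^{h'}$ be an algebraic set of pure dimension $h<h'$ and let $y\in\Gamma$, both defined over $K_1$. Let $\pi:K^{h'}\to K^h$ be a linear map generic over $K_1$.
\begin{enumerate}
\item Let $\mu$ be a linear form such that $(\pi,\mu)$ is generic over $K_1$. Let $F(x,Y)$ be the reduced equation of $(\pi,\mu)(\Gamma)$, in coordinates centred at the image of $y$. For each $i$, the coefficient of $Y^i$ has maximal absolute value among the coefficients of degree $i$.
\item For every $x'\in K^h$ there is $y'\in\Gamma$ with $\pi(y')=x'$ and $|y'-y|\leq|x'-\pi(y)|$.
\end{enumerate}
\end{Lem}
{\em Proof.}
Write the matrix of $(\pi,\mu)$ as $g\Lambda$, where $g$ is its left square block. Then $g^{-1}$ is generic over $K_1(\Lambda)$, and $F=F^0\circ g^{-1}$ up to a constant, with $F^0$ defined over $K_1(\Lambda)$. The coefficient of $Y^i$ is the value of the homogeneous part $F^0_i$ at the last column of $g^{-1}$. Its absolute value is $|F_i^0|_1$, which proves {\it 1}.

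For {\it 2} we may suppose $r=|x'-\pi(y)|\neq0$. Choose $\mu$ generic over $K_1(\pi,x')$. By {\it 1}, the reduction of $F$ at the radius $r$ is, up to a constant, monic in $Y$ of positive degree. Thus $F$ has a root above $x'$ with $|Y|\leq r$. This root is $\mu(y'-y)$ for a point $y'$ of the finite fibre of $\Gamma$ over $x'$. The choice of $\mu$ gives $|\mu(y'-y)|=|y'-y|$.
\fin

\section{The normal component of a Lipschitz vector field}\label{proof}

In this section we prove Theorem \ref{normal}. If the discriminant locus of a generic frame is empty, the branches are affine functions with constant differences. Then $\Pi_p$ is constant and there is nothing to prove. We exclude this case.

We fix a sequence of $1$-Lipschitz fields satisfying the hypothesis of the theorem. It defines a map $V:K^N\to K^N$ with $|V(p)-V(p')|\leq|p-p'|$. From now on points are taken with coordinates in $K$. Arguing by contradiction, it is enough to prove
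\begin{equation}\label{goal}
|V^\perp(p)-V^\perp(p')|\leq|p-p'|
\end{equation}
for all $p,p'\in X$ in the first case, and for all $p,p'\in X$ with $|p|,|p'|<1$ in the second.

\begin{Defi}
A vector-valued function $\psi$ is controlled at the scale $r$ on a set $S\subset K^N$ if $|\psi(p)|\leq r$ and $|\psi(p)-\psi(p')|\leq|p-p'|$ for all $p,p'\in S$.
\end{Defi}

\subsection{The sheets near a smooth point}\label{sheets}

Let $q$ be a smooth point of $X$ and let $a$ be any frame generic over $k(q)$, not necessarily in $\A$. By Bertini's theorem the fibre of $\pi|X$ through $q$ has $m$ points, and each $z_\alpha$ separates them. Therefore $\pi(q)\notin\Delta_a$. Let $\hat\rho\in K$ be the Euclidean distance from $\pi(q)$ to $\Delta_a$, and put
\[
\rho=\rho_a(q)=|\hat\rho|,\qquad U_a(q)=\{p\in X:\ |p-q|<\rho\}.
\]
For $t\in\tilde\B\subset K^d$, the branches give points $q_1(t),\dots,q_m(t)$ of $X$ over $\pi(q)+\hat\rho t$. We number them so that $q_1(0)=q$. By lemma \ref{alg}, the value $\delta_{ij}=|q_i(t)-q_j(t)|$ does not depend on $t$. We put
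\[
\Phi(t)=\{q_i(t):\ \delta_{1i}<\rho\},\qquad\Phi=\bigcup_{t\in\tilde\B}\Phi(t).
\]
For $p\in\Phi$ let $J(p)$ be the Jacobian matrix of the branch through $p$. For $v\in K^N$ we put
\[
\varphi_v(p)=z(v)-J(p)\pi(v)\in K^c .
\]

\begin{Lem}\label{flat}
We have $U_a(q)\subset\Phi$, and $|p-q|\leq\rho$ for $p\in\Phi$. Moreover:
\begin{enumerate}
\item Let $|v-V(q)|\leq\rho$. On any subset of $\Phi$, the function $V^\perp$ is controlled at the scale $\rho$ if and only if $\varphi_v$ is.
\item If $V^\perp$ is controlled at the scale $\rho$ on $\Phi(t)$ for a Zariski dense set of $t\in\B$, then it is controlled at the scale $\rho$ on $\Phi$.
\end{enumerate}
\end{Lem}
{\em Proof.}
Choose $t\in\B$ outside the sets $H$ given by lemma \ref{alg} for the non-zero coordinates of the functions $q_i-q$. By lemma \ref{reg} we have $|q_i(t)-q|\leq\rho$ for some $i$. The same inequality then holds on all of $\tilde\B$. At $t=0$ it gives $\delta_{1i}\leq\rho$. It follows that $|q_1(t)-q|\leq\rho$ on $\tilde\B$, and so $|p-q|\leq\rho$ on $\Phi$.

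By lemma \ref{alg}, we have $|q_1(t)-q|<\rho$ when $|t|<1$, which gives $U_a(q)\subset\Phi$. The same lemma gives, for points of $\Phi$,
\[
|q_i(t)-q_j(t')|=\max(\rho|t-t'|,\delta_{ij}).
\]
Applying it to the branches and to their differences we get
\[
|J(p)|\leq1,\qquad|J(p)-J(p')|\leq|p-p'|/\rho\qquad(p,p'\in\Phi).
\]
The matrix $\Pi_p$ is a smooth function of $J(p)$, so it satisfies the same two bounds. Multiplication by a matrix with these bounds preserves control at the scale $\rho$.

Put $n_v(p)=v-\Pi_pv$. Then $V^\perp-n_v=(1-\Pi)(V-v)$ is controlled on $\Phi$. If $\iota:K^c\to\ker\pi$ is the inverse of $z$, we have
\[
\varphi_v=(z-J\pi)\,n_v,\qquad n_v=(1-\Pi)\,\iota\,\varphi_v .
\]
This proves {\it 1}.

Under the hypothesis of {\it 2}, the inequalities $|\varphi_v(q_i(t))|\leq\rho$ and $|\varphi_v(q_i(t))-\varphi_v(q_j(t))|\leq\delta_{ij}$ hold for the sheets in $\Phi$ and a Zariski dense set of $t$. By lemma \ref{alg} they hold on $\tilde\B$, and also $|\varphi_v(q_i(t))-\varphi_v(q_i(t'))|\leq\rho|t-t'|$. Hence $\varphi_v$ is controlled on $\Phi$.
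\fin

We say that a property holds for {\it very general} $t$ if it holds outside a countable union of algebraic hypersurfaces.

\begin{Lem}\label{move}
Let $s\in K^N$ with $|s-q|\leq\rho$, and let $a'$ be a frame generic over $k(s)$. Then $a'$ is generic over $k(q_1(t))$ for very general $t\in\B$.
\end{Lem}
{\em Proof.}
Put $\hat r=t_0\hat\rho$, with $t_0\in\C$ generic over $k(s,a',\hat\rho)$. For a polynomial $\sum P_{\mu i}A^\mu R^i$ over $k(s)$, the absolute value at $(a',\hat r)$ is $\max|P_{\mu i}|\rho^i$. It follows that $a'$ is generic over $k(s,\hat r)$.

Put $k_1=\res k(s,\hat r)$ and $k_2=\res k(s,\hat r,q_1(t))$. Since $q_1(t)\in X$, inequality (\ref{abh}) gives $\trdeg(k_2/k_1)\leq d$. The residue $\omega(t)$ of $(q_1(t)-s)/\hat r$ has coordinates in $k_2$, and $\pi(\omega(t))$ is an invertible affine function of $t$. So for very general $t$ the vector $\omega(t)$ has transcendence degree at least $d$ over $k_1(a')$. Thus $\trdeg(k_2(a')/k_1)\geq N^2+d$, and $\trdeg(k_2(a')/k_2)=N^2$.
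\fin

\subsection{The discriminant along a generic line}

In this subsection and the next one, $q$ is a smooth point of $X$ and $a\in\A$ is generic over $k(q)$. We translate $q$ to the origin. We write $u=(x_1,\dots,x_{d-1})$ and $\tau=x_d$. We denote by $\mathcal L\subset K^d$ the line $u=0$, with coordinate $\tau$ and direction $e=(0,\dots,0,1)$.

\begin{Lem}\label{line}
The projective closure of $\Delta_a$ does not contain the point at infinity of $\mathcal L$. The line $\mathcal L$ meets $\Delta_a$ transversally, at smooth points $\eta_j$ above which $Z_a(X)$ is smooth. We have $\rho=\min|\eta_j|$. If $\ell_j$ is the linear form which vanishes on the tangent space of $\Delta_a$ at $\eta_j$ and satisfies $\ell_j(e)=1$, then
\begin{equation}\label{slopes}
|\ell_j|\leq1,\qquad|\eta_i|\,|\ell_i-\ell_j|\leq|\eta_i-\eta_j|.
\end{equation}
\end{Lem}
{\em Proof.}
Write $\pi=g\pi_0$, where $g$ is the left square block of $\pi$. The set $Z_a(X)$, and hence the reduced equation $D$ of $g^{-1}\Delta_a$, is defined over $K_1=k(q,\pi_0,z)$. The vector $e_0=g^{-1}e$ is generic over $K_1$, and $D(0)\neq0$. The first two assertions follow from Bertini's theorem.

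The homogeneous parts of $D$ satisfy $|D_i(e_0)|=|D_i|_1$. For $r<\min|\eta_j|$ the constant term of $D(\tau e_0)$ strictly dominates the other terms at the radius $r$. The same is then true for $D$, which has no zero with $|x|\leq r$. Thus $\rho=\min|\eta_j|$.

Differentiating $D(\eta_je_0)=0$ shows that the differential of $\eta_j$ with respect to $e_0$ is $-\eta_j\,\ell_j\circ g$. Lemma \ref{der}, applied to $\eta_j$ and to $\eta_i-\eta_j$, gives $|\ell_j|\leq1$ and $|\eta_i\ell_i-\eta_j\ell_j|\leq|\eta_i-\eta_j|$. This implies (\ref{slopes}).
\fin

The field $V$ does not descend to the target of $\pi$. The next lemma makes up for this.

\begin{Lem}\label{lift}
There are points $y_j\in S_a$ above the $\eta_j$, with $|y_j|\leq|\eta_j|$, which have the following property. For $i\neq j$, after exchanging $i$ and $j$ if necessary, there is $y\in S_a$ above $\eta_j$ with $|y-y_i|\leq|\eta_i-\eta_j|$.
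\end{Lem}
{\em Proof.}
The reduced curve $\Gamma=X\cap\{u=0\}$ is defined over $K_0=k(q,u)$. It is finite of degree $m$ over $\mathcal L$. We identify $\ker u$ with $K^{c+1}$ by a basis defined over $k(u)$. The restrictions of $\tau,z_1,\dots,z_c$ to this space are generic over $K_0$. There are two cases for $\eta_j$.

(A) {\it The fibre of $\Gamma$ has fewer than $m$ points.} It then contains a point $y_j$ which is singular on $\Gamma$ or critical for $\tau|\Gamma$. This is the only case if $c=1$, and then $y_j\in\Sigma_a(X)$. The point $y_j$ is algebraic over the field generated over $K_0$ by the coefficients $\tau_h$ of the form $\tau$. The vector $\partial y_j/\partial\tau_h$ is zero if $y_j$ is singular, and tangent to $\Gamma$ otherwise. In both cases it is annihilated by $\tau$. From $\eta_j=\tau(y_j)$ we obtain
\[
\left(\partial\eta_j/\partial\tau_h\right)_h=y_j ,
\]
which is the identity of \cite{BH} and \cite{T}. Lemma \ref{der} gives $|y_j|\leq|\eta_j|$. It also gives $|y_i-y_j|\leq|\eta_i-\eta_j|$ when $\eta_i$ and $\eta_j$ are both in case (A).

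(B) {\it The fibre has $m$ points.} It then contains two distinct points $y_j,y_j'$ with the same coordinate $z_\alpha$, for some $\alpha$. We claim that the form $\tau$ is generic over $K_0(y_j)$.

Let $k_0\subset k_1\subset k_2$ be the residue fields of the algebraic closures of $K_0$, $K_0(y_j)$ and $K_0(y_j,y'_j)$. By (\ref{abh}) we have $\trdeg(k_1/k_0)\leq1$ and $\trdeg(k_2/k_0)\leq2$. Let $\sigma\in\mathbf P^c(k_2)$ be the reduction of the direction of $y_j-y_j'$. The forms $\tau$ and $z_\alpha$ vanish at $\sigma$. Their $2c+2$ coefficients have transcendence degree at least $2c+1$ over $k_1$, so $\sigma$ is not defined over $k_1$. They have transcendence degree at least $2c$ over $k_2$, so $\tau$ is a generic point over $k_2$ of the hyperplane of forms vanishing at $\sigma$. A non-zero polynomial over $k_1$ vanishing at $\tau$ would therefore be divisible by the equation of this hyperplane. As $k_1$ is algebraically closed, $\sigma$ would be defined over $k_1$. This proves the claim.

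It follows that $|y_j|=|\tau(y_j)|=|\eta_j|$. By lemma \ref{reg}, applied to $\Gamma$ at $y_j$, there is above each $\eta_i$ a point of $\Gamma$ at distance at most $|\eta_i-\eta_j|$ from $y_j$. This point belongs to $Z_a(X)=S_a$.
\fin

We number the $\eta_j$ so that $|\eta_1|=\rho$, and we put
\[
v=V(y_1),\qquad w=\pi(v),\qquad w_j=w-\ell_j(w)\,e .
\]
Then $|v-V(q)|\leq\rho$, and $w_j$ is tangent to $\Delta_a$ at $\eta_j$.

\begin{Lem}\label{speed}
We have $w_1=w$ and $|w_i-w_j|\leq|\eta_i-\eta_j|$.
\end{Lem}
{\em Proof.}
A point $y\in S_a$ above $\eta_j$ is a smooth point of $S_a$, by lemma \ref{line}. Hence $\ell_j(\pi V(y))=0$. In particular $\ell_1(w)=0$. With $y$ as in lemma \ref{lift} we get
\[
(\ell_i-\ell_j)(w)=(\ell_i-\ell_j)\big(w-\pi V(y_i)\big)+\ell_j\big(\pi V(y)-\pi V(y_i)\big).
\]
Since $|w-\pi V(y_i)|\leq|y_1-y_i|\leq|\eta_i|$, both terms have absolute value at most $|\eta_i-\eta_j|$, by (\ref{slopes}).
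\fin

\subsection{Two maximum principles}

We describe first the behaviour of the branches near the $\eta_j$ and at infinity. These analytic statements are applied to each term of the sequences involved.

Near $\eta_j$ the hypersurface $\Delta_a$ has an equation $\tau=\eta(u)$. By Puiseux's theorem with parameters, each branch is a holomorphic function $\Xi(u,\zeta)$ of $u$ and of a root $\zeta$ of $\tau-\eta(u)$. Each difference $g=\xi_{i\alpha}-\xi_{i'\alpha}$, with $i\neq i'$, is a power of $\zeta$ times a unit. The derivative $\partial_{w_j}(\tau-\eta(u))$ vanishes along $\mathcal L$. We deduce two facts.
\begin{itemize}
\item[(i)] The function $\partial_{w_j}g/g$ is bounded on $\mathcal L$ near $\eta_j$.
\item[(ii)] If the branch $\xi_i$ tends to $z(y_1)$ as $\tau\to\eta_1$ on $\mathcal L$, then $\partial_w\xi_i$ tends to $z(v)$. Indeed, the smooth germ of $S_a$ at $y_1$ is parametrized by $(u,\eta(u),\Xi(u,0))$, and $v$ is tangent to it. Such a branch exists because $X$ has pure dimension.
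\end{itemize}
Near the point at infinity of $\mathcal L$, each $g$ is similarly a rational power of $\tau$ times a unit in $u/\tau$ and a root of $1/\tau$. Therefore:
\begin{itemize}
\item[(iii)] The function $\partial_{w_j}g/g$ tends to $0$ at infinity on $\mathcal L$.
\end{itemize}

\begin{Lem}\label{max1}
Let $\tau\in\mathcal L\setminus\Delta_a$ satisfy $|\tau-\eta_1|\leq|\tau-\eta_j|$ for all $j$. Then at this point
\[
|\partial_w(\xi_{i\alpha}-\xi_{i'\alpha})|\leq|\xi_{i\alpha}-\xi_{i'\alpha}|\qquad\mbox{for all } i,i',\alpha .
\]
\end{Lem}
{\em Proof.}
Let $E_{hj}\in K(\tau)$ be the $h$-th elementary symmetric function, for $h\geq1$, of the quotients $\partial_{w_j}g/g$ restricted to $\mathcal L$. By (i) and (iii), its poles are among the $\eta_i$ with $i\neq j$, and it vanishes at infinity. By $(*)$ the maximum
\[
M=\max_{h,j,r}\,|E_{hj}|_{\eta_j,r}^{1/h}
\]
exists. Suppose that $M>1$. Choose $h,j,r$ realizing the maximum, with $r$ as large as possible.

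Consider a point of the disc $|\tau-\eta_j|\leq r$ outside a suitable finite set of residue classes. At this point $|\partial_{w_j}g/g|\leq M$ for every $g$, and $|\partial_eg/g|\leq1/r$ by lemma \ref{alg}. If $\eta_i$ lies in the disc, lemma \ref{speed} gives $|\partial_{w_i}g/g-\partial_{w_j}g/g|\leq1$. Hence
\[
|E_{hi}-E_{hj}|_{\eta_j,r}\leq M^{h-1}<M^h,
\]
and $E_{hi}$ and $E_{hj}$ have the same reduction on the disc.

By the choice of $r$ this reduction has negative degree, so it has a pole. The corresponding residue class contains a pole $\eta_i$ of $E_{hj}$. By $(*)$ we have $|E_{hi}|_{\eta_i,r'}>M^h$ for $r'$ slightly smaller than $r$, a contradiction.

Thus $M\leq1$. Let $\tau$ be as in the statement and $r=|\tau-\eta_1|$. Then $|\tau-\eta_j|=\max(r,|\eta_1-\eta_j|)$ for all $j$, so the denominator of $E_{h1}$ attains its norm at $\tau$. It follows that $|E_{h1}(\tau)|\leq|E_{h1}|_{\eta_1,r}\leq1$ for all $h$. Hence $|\partial_wg/g|\leq1$ at $\tau$.
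\fin

\begin{Lem}\label{max2}
We have $|\varphi_v|\leq\rho$ on $\Phi(0)$.
\end{Lem}
{\em Proof.}
Fix $\alpha$. Let $F(\tau,Y)$ and $G(\tau,Y)$ be the restrictions to $u=0$ of $F_\alpha$ and of its derivative along the constant vector $(w,z_\alpha(v))$. With $\varphi_i=z_\alpha(v)-\partial_w\xi_{i\alpha}$ we have
\[
G-\varphi_i\,\partial_YF=\sum_{j}(\varphi_j-\varphi_i)\prod_{h\neq j}(Y-\xi_{h\alpha}).
\]
Let $r\geq\rho$. Let $\tau$ be as in lemma \ref{max1}, with $|\tau|\leq r$, and let $i$ be an index with $|\xi_{i\alpha}(\tau)|\leq r$. Then $|\varphi_j-\varphi_i|\leq\max(r,|\xi_{j\alpha}|)$ at $\tau$, and we obtain
\begin{equation}\label{key}
\big|G(\tau,\cdot)-\varphi_i(\tau)\,\partial_YF(\tau,\cdot)\big|_r\leq|F|_r .
\end{equation}
Let $\bar F$ be the reduction of $F$ at the radius $r$. It vanishes at the origin and, by lemma \ref{reg}, each of its non-zero homogeneous parts contains a pure power of $Y$. This has three consequences.
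\begin{itemize}
\item An index $i$ as above always exists.
\item We have $|\partial_YF(\tau,\cdot)|_r=|F|_r/r$ for all $|\tau|\leq r$.
\item The polynomial $\partial_Y\bar F$ is monic in $Y$ up to a constant. Its order and its degree are one less than those of $\bar F$.
\end{itemize}

We claim that $\theta(r)=|G|_r/|F|_r$ is at most $1$ for $r\geq\rho$. Suppose not. Since $\deg G<\deg F$, there is a largest $r\geq\rho$ at which $\theta$ attains its maximum. Let $\bar G$ be the reduction of $G$ at this radius. Inequality (\ref{key}) applies to all $\tau$ in the disc outside finitely many residue classes. As $\theta(r)>1$, it shows that $\bar G=\psi(\tau)\,\partial_Y\bar F$ for a non-zero polynomial $\psi$. The choice of $r$ and $(*)$ give $\deg\bar G<\deg\bar F$, so $\psi$ is constant.

If $r>\rho$, then $\theta$ has exponent $-1$ just below $r$. This contradicts the maximality of $\theta(r)$.

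If $r=\rho$, use (ii) to choose $\tau$ very close to $\eta_1$ and a branch with $|\xi_{i\alpha}(\tau)|\leq\rho$ and $|\varphi_i(\tau)|\leq\rho$. Then (\ref{key}) gives $|G(\tau,\cdot)|_\rho\leq|F|_\rho<|G|_\rho$. So $\psi$ vanishes at the residue class of $\eta_1$, which is again a contradiction.

This proves the claim. The point $\tau=0$ satisfies the hypothesis of lemma \ref{max1}. Inequality (\ref{key}), with $\tau=0$ and $r=\rho$, now gives $|\varphi_i(0)|\leq\rho$ for the branches through the points of $\Phi(0)$.
\fin

\begin{Pro}\label{local}
If $q$ is a smooth point of $X$ and $a\in\A$ is generic over $k(q)$, then $V^\perp$ is controlled at the scale $\rho_a(q)$ on $U_a(q)$.
\end{Pro}
{\em Proof.}
By lemma \ref{max1} at $\tau=0$ and lemma \ref{max2}, the function $\varphi_v$ is controlled at the scale $\rho$ on $\Phi(0)$. So is $V^\perp$, by lemma \ref{flat}.

By lemma \ref{move}, with $s=q$, this conclusion applies also to the point $q_1(t)$ for very general $t\in\B$. Since $\rho_a(q_1(t))=\rho$, it says that $V^\perp$ is controlled at the scale $\rho$ on $\Phi(t)$. We conclude by the second part of lemma \ref{flat}.
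\fin

\subsection{Proof of the extension theorem}

At a given point of $X$ all the frames of $\A$ may fail to be generic. We choose the frame by looking at a nearby point of a subvariety of dimension $d-1$.

\medskip\noindent
{\em Proof of Theorem \ref{normal}.}
Let $p$ be a smooth point of $X$, with $|p|<1$ in the second case. We show that there is $r(p)\in|K^*|$ such that the set
\[
\{p'\in X:\ |p'-p|<r(p)\}
\]
consists of smooth points, and $V^\perp$ is controlled on it at the scale $r(p)$.

Take $d+1$ auxiliary frames whose coefficients are algebraically independent over $k(\A)$. By (\ref{abh}) and lemma \ref{choice}, one of them, say $b$, is generic over $k(p)$. We use the notation of subsection \ref{sheets} for $p$ and $b$, writing $\rho=\rho_b(p)$, $p_i(t)$ and $\Phi(t)$. By lemma \ref{reg} there is $s\in Z_b(X)$ with $|s-p|\leq\rho$. By (\ref{abh}),
\[
\trdeg\big(\res k(b,s)/k(b)\big)\leq d-1 .
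\]
In the second case $0\in Z_b(X)$, so $\rho\leq|p|$ and $|s|<1$. Then either $s=0$ and this transcendence degree is zero, or the inequality is strict. In all cases the transcendence degree is less than $\#\A$. Lemma \ref{choice} gives a frame $a\in\A$ which is generic over $k(b,s)$.

Let $t\in\B$ be very general and $q=p_1(t)$. By lemma \ref{move} the frame $a$ is generic over $k(q)$, so proposition \ref{local} applies to $q$. We have $\rho_a(q)\geq\rho$. Indeed, let $P$ be an equation of the hypersurface $\pi_b(Z_a(X))$, where $\pi_b$ is the projection of the frame $b$. The reduction of $P(\pi_b(p)+\hat\rho T)$ does not vanish at $t$. Hence $Z_a(X)$ has no point at distance less than $\rho$ from $q$, while by lemma \ref{reg} it has one at distance at most $\rho_a(q)$.

If $\rho_a(q)>\rho$ for one such $t$, then $p\in U_a(q)$ and we take $r(p)=\rho_a(q)$. Otherwise $\rho_a(q)=\rho$ and $\Phi(t)\subset U_a(q)$ for very general $t$. Then lemma \ref{flat} shows that $V^\perp$ is controlled at the scale $\rho$ on $U_b(p)$, and we take $r(p)=\rho$.

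Finally put $r(p)=0$ at the singular points. If $|p-p'|<\max(r(p),r(p'))$, then (\ref{goal}) holds by the property just proved. Otherwise $|V^\perp(p)|$ and $|V^\perp(p')|$ are both at most $|p-p'|$, and (\ref{goal}) holds again.
\fin

\section{An example}

We show that the number of projections in the local assertions of Theorems \ref{normal} and \ref{strat} cannot be lowered.

Let $d\geq3$. Put $Q=x_0^2+\cdots+x_d^2$, and denote by $\langle\cdot,\cdot\rangle$ the associated bilinear form. Let $R(x_0,\dots,x_d)$ be a quartic form which does not vanish identically on the irreducible quadric $x_0=Q=0$. We put
\[
f=x_0Q-R .
\]
For general $R$ the hypersurface $f=0$ of $\C^{d+1}$ has an isolated singularity at $0$, by Bertini's theorem. For $l\geq0$ let $X=\{f=0\}\times\C^l$ be the trivial family with this fibre, and put $n=d+l$. We regard $f$, $Q$, $R$ and $\langle\cdot,\cdot\rangle$ as defined on $\C^{n+1}$.

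\begin{The}\label{sharp}
Let $\pi_1,\dots,\pi_{d-2}:(\C^{n+1},0)\to(\C^n,0)$ be holomorphic submersions whose kernels at $0$ form a general $(d-2)$-tuple of lines. Let $\Delta_i$ be the discriminant locus of $\pi_i|X$. Then no Lipschitz stratification of $(X,0)$ has its skeleton $X^{n-1}$ contained in $\bigcup_i\pi_i^{-1}(\Delta_i)$.
\end{The}
{\em Proof.}
Let $e^1,\dots,e^{d-2}$ span the kernels. By generality we have $e_0^i\,Q(e^i)\neq0$, so each $\pi_i|X$ has degree three. The quadric $x_0=Q=0$ has dimension $d-2$ in $\mathbf P^d$. Hence there is $\omega\in\C^{d+1}\times\{0\}$ with
\[
\omega_0=Q(\omega)=0,\qquad\langle\omega,e^i\rangle=0\ \mbox{ for all } i,\qquad R(\omega)\neq0 .
\]
For small $s>0$ put $x=sy$, and write $A=y_0$ and $B=Q(y)$. The equation of $X$ becomes $AB=sR(y)$.

We show first that if $sy\in X$ and $\|y-\omega\|\leq s^{2/5}$, then $\pi_i(sy)\notin\Delta_i$. Put $e=e^i$ and $U=\langle y,e\rangle$. The numbers $A$, $B$ and $U$ are $O(s^{2/5})$. The equation of $X$ gives $1/B=O(s^{-3/5})$. So $A^2$, $U^2$ and $s$ are $o(B)$.

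The fibres of $\pi_i$ are the orbits of the flow $\gamma(x,t)$ of a holomorphic vector field with value $e$ at $0$. For $t$ in the unit disc we have
\[
H(t):=s^{-3}f(\gamma(sy,st))=(A+te_0)\big(B+2tU+t^2Q(e)\big)+O(s).
\]
Since $H(0)=0$, the maximum principle gives
\[
H(t)/t=e_0B+2AU+t\big(2e_0U+AQ(e)\big)+t^2e_0Q(e)+O(s).
\]
Substitute $t=\sqrt B\,t'$ and divide by $B$. As $s\to0$, the result converges locally uniformly to $e_0(1+Q(e)t'^2)$, uniformly in $y$. By Rouch\'e's theorem $H$ has two distinct non-zero roots near $0$. So the fibre of $\pi_i|X$ through $sy$ has three points, as claimed.

The functions $A,B$ are part of a system of coordinates at $\omega$. For $\beta=1,2$, the implicit function theorem gives a point $p_\beta=sy^\beta\in X$ with $A(y^\beta)=\beta\sqrt s$ and $\|y^\beta-\omega\|=O(\sqrt s)$. As $s\to0$ the tangent hyperplane of $X$ at $p_\beta$ tends to the kernel of
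\[
\beta^{-1}R(\omega)\,dA+\beta\,dB\quad\mbox{at }\omega .
\]
These two limits are distinct. There is therefore a unit vector $\theta$ tangent to $X$ at $p_1$ whose distance to the tangent hyperplane at $p_2$ is bounded below by a constant $\varepsilon>0$.

Suppose that $X^{n-1}\subset\bigcup_i\pi_i^{-1}(\Delta_i)$. For small $s$ the distance from $p_1$ to $X^{n-1}$ is at least $s^{7/5}/2$. The field which is zero on $X^{n-1}$ and equal to $s^{7/5}\theta$ at $p_1$ is stratified and $2$-Lipschitz. A stratified $2C$-Lipschitz extension would give
\[
\varepsilon s^{7/5}\leq2C\|p_1-p_2\|=O(s^{3/2}),
\]
which is false for small $s$.
\fin

The singular locus and the polar variety of $\pi_i$ are contained in $\pi_i^{-1}(\Delta_i)$. Thus the statement conjectured by Henry and Mostowski for families of surfaces fails for fibres of every dimension $d\geq3$, even when the family is trivial.

\end{document}
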